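\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Asymptotic stability of Q-balls]{Asymptotic stability of thin-wall Q-balls for the 3D cubic--quintic Klein--Gordon equation}
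\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen and Yang proposed the three-dimensional cubic--quintic equations as models for the asymptotic stability of solitons with internal modes. We prove such a result for the relativistic model
\[
\partial_{tt}u-\Delta u+u-|u|^2u+|u|^4u=0 .
\]
For all but countably many $\omega=1-\Omega^2$ near the endpoint $3/16$, the standing wave $e^{i\Omega t}Q_\omega$ is asymptotically stable in the energy space: every nearby solution splits into a moving soliton and a free wave. No symmetry, spectral condition or Fermi Golden Rule is assumed. These solitons have at least $c(3/16-\omega)^{-3}$ internal modes, which are degenerate, may resonate with each other, and radiate only through high harmonics. We verify the Fermi Golden Rule at every order by continuing the radiation amplitude analytically in $\omega$ until it becomes the coefficient of an exponential tail, which can be computed.
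\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Conservation laws can keep a solution near a soliton, but they do not decide whether it settles down. The main obstruction is the presence of internal modes, the localized time-periodic solutions of the linearized equation. Such a mode is expected to lose its energy through a harmonic that lies in the continuous spectrum. This requires a coupling coefficient to be nonzero, a condition known as the Fermi Golden Rule.

\medskip
The mechanism goes back to Sigal \cite{Si}, Buslaev--Perelman \cite{BP} and Soffer--Weinstein \cite{SW}. The general theorems \cite{BC,Cu,Ba,CM1} allow many internal modes, but they assume the Fermi Golden Rule, nonresonance of the frequencies, and spectral conditions on the continuum. For specific equations these hypotheses have been checked when there are few modes and the radiating harmonic is low. Examples are one-dimensional Schr\"odinger solitons \cite{Ma}, kinks \cite{CLY}, and the abelian Higgs vortex under equivariant perturbations \cite{LPPSS}. In \cite{CM2} analyticity in the exponent is used to treat the third harmonic, while the fourth remains a hypothesis.

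\medskip
Chen and Yang \cite{CY} observed that no such theorem was known for a natural translation-invariant power-type model in three dimensions. Their first candidate is
\begin{equation}\label{KG}
\partial_{tt}u-\Delta u+u+f(|u|^2)u=0,\qquad f(\rho)=\rho^2-\rho,\qquad u:\R\times\R^3\to\mathbb C .
\end{equation}
Its standing waves $e^{i\Omega t}Q_\omega$ are the Q-balls of Coleman \cite{Co}. Here $\Omega>0$, $\omega=1-\Omega^2\in(0,\frac3{16})$, and $Q=Q_\omega$ is the positive radial solution of $-\Delta Q+\omega Q-Q^3+Q^5=0$. In the thin-wall regime $\epsilon=\frac3{16}-\omega\to0$, the paper \cite{CY} determines the discrete spectrum of the scalar Hessian and shows that the Schr\"odinger linearization has unboundedly many internal modes. Orbital stability for \eqref{KG} is classical \cite{Sh,GSS}, and the vibrations of Q-balls are studied formally and numerically in \cite{KNS,CDRS}. We know of no earlier asymptotic stability theorem for Q-balls in three dimensions.

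\medskip
Write \eqref{KG} as $\dot\bu=\cA\bu+\cN(\bu)$ for $\bu=(u,\partial_tu)\in\cH=H^1\times L^2$, where $e^{t\cA}$ is the free flow. Phase rotations and translations are generated by $\cT=(i,-\nabla)$, so that $e^{\vartheta\cdot\cT}\bu=e^{i\vartheta_0}\bu(\cdot-\vartheta')$ for $\vartheta=(\vartheta_0,\vartheta')\in\R^{1+3}$. For $p=(\Omega,v)$ with $|v|<1$, put $\gamma=(1-|v|^2)^{-1/2}$, let $x_v$ be $x$ with its component along $v$ multiplied by $\gamma$, and set
\[
\lambda(p)=(\Omega/\gamma,v),\qquad \phi_p=e^{-i\Omega\gamma v\cdot x}Q_\omega(x_v),\qquad \Phi_p=(\phi_p,\lambda(p)\cdot\cT\phi_p).
\]
Then $e^{t\lambda(p)\cdot\cT}\Phi_p$ is the Q-ball with velocity $v$. Our main result is the following.

\begin{thm}\label{main}
There are $\epsilon_0>0$ and a countable set $\mathcal E$ with the following property. Let $1-\Omega_0^2\in(\frac3{16}-\epsilon_0,\frac3{16})\setminus\mathcal E$ and $p_0=(\Omega_0,0)$. If $\alpha=\|\bu(0)-\Phi_{p_0}\|_\cH$ is small enough, the solution of \eqref{KG} is global, and there are $p_+$, $\bw_+\in\cH$ and $\vartheta\in C^1([0,\infty);\R^4)$ such that
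\[
\big\|\bu(t)-e^{\vartheta(t)\cdot\cT}\Phi_{p_+}-e^{t\cA}\bw_+\big\|_\cH\to0,\qquad \dot\vartheta(t)\to\lambda(p_+)\qquad(t\to+\infty).
\]
Moreover, $|p_+-p_0|+\|\bw_+\|_\cH\lesssim\alpha$.
\end{thm}

The same holds as $t\to-\infty$. The admissible size of $\alpha$ depends on $\Omega_0$. We obtain no rate of convergence, and we make no claim for $\omega\in\mathcal E$ or away from the endpoint.

\medskip
The theorem rests on a description of the internal modes. Perturbations of $Q$ of the form $\psi^+e^{i\nu t}+\overline{\psi^-}e^{-i\nu t}$ lead to $\cP(\nu)\psi=0$, where
\[
\cP(\nu)=-\Delta+\begin{pmatrix}\kappa_+^2&0\\0&\kappa_-^2\end{pmatrix}+\cW,\qquad
\cW=\begin{pmatrix}3Q^4-2Q^2&2Q^4-Q^2\\2Q^4-Q^2&3Q^4-2Q^2\end{pmatrix},
\]
and $\kappa_\pm^2=1-(\Omega\pm\nu)^2$. For $\nu>0$, the channel $\psi^+$ opens at $\nu=1-\Omega$ and the channel $\psi^-$ at $\nu=1+\Omega$. In the sector of angular momentum $\ell$ we identify $\psi$ with its radial part. A nonzero solution that is regular at the origin is called a \emph{bound state} if $(r\psi)'\in L^2(0,\infty)$. For $0<\nu<1-\Omega$ the bound states are the \emph{internal modes}. For larger $\nu$ they are the embedded eigenfunctions and threshold resonances.

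Given an internal mode $(\nu,\ell,\psi)$, let $\Upsilon=(x_1+ix_2)/|x|$ and $D=\nu\zeta\partial_\zeta$. We look for formal series
\begin{equation}\label{harm}
\Psi^\pm=Q+\sum_{a\ge1}\zeta^a\Psi_a^\pm(r)\Upsilon^{a\ell},\qquad
\big(\Delta+(\Omega\pm D)^2-1-f(\Psi^+\Psi^-)\big)\Psi^\pm=0,
\end{equation}
with $\Psi_1=\psi$. This is \eqref{KG} for $e^{-i\Omega t}u$ and its conjugate, regarded as independent unknowns, with $\zeta=e^{i\nu t}$. At order $a$ it reads $\cP(a\nu)\Psi_a=\Sigma_a$ in the single sector $a\ell$, and $\Sigma_a$ is determined by the lower orders.

\begin{thm}\label{spec}
There are $\epsilon_0>0$ and a countable set $\mathcal E$ such that the following holds for $\omega\in(\frac3{16}-\epsilon_0,\frac3{16})\setminus\mathcal E$.
\begin{enumerate}
\item There is no bound state with $\nu\ge1-\Omega$.
\item There are finitely many internal modes $(\nu_j,\ell_j)$, and $\sum_j(2\ell_j+1)\gtrsim\epsilon^{-3}$. Each is simple in its sector and analytic in $\omega$. No integer combination of the $\nu_j$ equals $1-\Omega$, and every one that vanishes does so identically near $\omega$. The ratios $\nu_j/\ell_j$ of the nonradial modes are distinct, and the ratio of two different radial frequencies is not constant in $\omega$.
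\item {\rm(Fermi Golden Rule.)} Let $N_j$ be the least integer with $N_j\nu_j>1-\Omega$. Then \eqref{harm} has a unique exponentially decaying solution at each order $2\le a<N_j$, and none at order $N_j$.
\end{enumerate}
\end{thm}

Heuristically, a thin-wall Q-ball is a liquid drop of radius $R\sim\epsilon^{-1}$. Its slowest modes are capillary waves with $\nu\sim\epsilon^{3/2}$, so $N_j$ is very large and the coefficient in (3) cannot be evaluated directly. We instead fix the mode and the order $N$, and let the drop grow. The frequency $N\nu$ then falls below the threshold, and the outgoing wave turns into an exponential tail. Moving the wall by $\delta$ multiplies the tail of $Q$ by $e^{\sqrt\omega\delta}$, and this factor contains every harmonic. So the amplitude is nonzero for large $R$, and by analyticity it is nonzero outside a discrete set.

\medskip
Three further points make this argument work. First, every mode has to survive as $R\to\infty$; we prove a monotonicity formula that holds uniformly in $\ell$ and $\nu$. Second, the harmonics of a radial mode are nearly resonant, and the nonlinear acoustics of the interior must be computed. Third, Theorem~\ref{spec}(3) concerns only pure powers of highest-weight vectors, and we cannot exclude resonances among the $\nu_j$. A symmetry argument shows that these pure powers suffice.

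We borrow the refined profile from \cite{CM1}, and the treatment of a time-dependent phase and translation from \cite{Be,NS}. Series like \eqref{harm} are used for threshold amplitudes in field theory \cite{Br}. The first step of Lemma~\ref{wall} is in the spirit of Perelman's positivity argument \cite{Pe}.

\medskip
Section~2 collects the asymptotics of $Q_\omega$ and studies the limiting wall. Section~3 follows the discrete spectrum along the branch. Theorem~\ref{spec} is proved in Section~4, and Theorem~\ref{main} in Section~5.

\section{Asymptotics of $Q_\omega$ and the limiting wall}

\subsection{The profile}
Let
\[
V_+=\omega-3Q^2+5Q^4,\qquad V_-=\omega-Q^2+Q^4,\qquad L_\pm=-\Delta+V_\pm .
\]
The ground state is unique and analytic in $\omega$. The operator $L_-$ is nonnegative with kernel spanned by $Q$, and $L_+$ has one negative eigenvalue and kernel spanned by $\nabla Q$; see \cite{KOPV,LR}. Define $R$ by $Q(R)^2=3/8$, and put $h=1/R$ and $\xi=r-R$. By \cite[Theorem 4]{LR}, as $\epsilon\to0$ we have $\epsilon R\to\sqrt3/4$, $\partial_\omega\log\|Q\|_{L^2}\to+\infty$, and $Q(R+\xi)-P(\xi)\to0$ uniformly, where
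\[
P^2=\tfrac34y,\qquad y=(1+e^{\sqrt3\xi/2})^{-1}.
\]
Let $Q^*$ be the largest root of $\omega+f(q^2)$. We use the constants
\[
\rho_*=\tfrac34=\lim(Q^*)^2,\qquad \sigma=\int_\R P'^2=\tfrac{3\sqrt3}{64},\qquad \lim\Omega^2=\tfrac{13}{16}.
\]
Comparison arguments, as in \cite[Section 2]{CY}, give the following bounds uniformly in $\epsilon$. For $\xi\le0$, the function $Q-Q^*$ and its derivatives are $O(e^{c\xi})$. For $\xi\ge0$, we have $|Q^{(j)}|\lesssim Q$ and $-Q'/Q=\sqrt\omega+1/r+O(e^{-c\xi})$.

In Sections 2--4, $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2(r^2dr)$, and $\Lambda=\ell(\ell+1)$. In the sector $\ell$,
\begin{equation}\label{LQ}
L_+Q'=(\Lambda-2)Q'/r^2 .
\end{equation}
We write $\varpi=e^{\eta\max(\xi,0)}$, where $\eta>0$ is small. Constants, and the required size of $R$, may depend on $\eta$.

\begin{lem}\label{res}
Let $R$ be large and $\int_0^\infty wQ'\,dr=0$.
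\begin{enumerate}
\item In every sector, $\la L_+w,w\ra\gtrsim\|w\|^2+\|w'\|^2+\Lambda\|w/r\|^2$. The same inequality holds for $e^{\eta\xi/2}w$.
\item Suppose that $\ell$ is fixed, $\nu$ is small, $(L_+-\nu^2)w=H$, and $w=o(Q\varpi)$ at infinity. Then $\sup(|w|+|w'|)/(Q\varpi)\lesssim\sup|H|/(Q\varpi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $P'$ has no zeros, the limiting operator $-\partial_\xi^2+V_+(P)$ on the line is nonnegative, with kernel spanned by $P'$. Its potential has positive limits at both ends. Localizing to the wall and to its complement gives (1), because the weight changes the orthogonality condition only by $O(\eta)$.

For (2), constants are strict supersolutions for $\xi\le-\xi_0$, and $Q\varpi$ is one for $\xi\ge\xi_0$, where $\xi_0=\xi_0(\eta)$. If the estimate failed, the maximum principle would therefore produce a nonzero element of the limiting kernel that is orthogonal to $P'$.
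\end{proof}

\subsection{The derivative along the branch}
Until the end of Section 4, a dot denotes $\dot\omega\,\partial_\omega$, where
\[
\dot\omega=2\int_0^\infty Q'^2dr\Big/\int_0^\infty Q^2r\,dr\approx h^2 .
\]

\begin{lem}\label{Z}
Let $Z=\dot Q+Q'$ and $\Xi=\dot Q+hrQ'=Z+h\xi Q'$. Then $\dot R=1+O(h^2)$ and
\[
|Z|+|Z'|\lesssim h^2Q\varpi,\qquad |\Xi|+|\Xi'|\lesssim(h^2+he^{\eta\xi})Q .
\]
\end{lem}

\begin{proof}
In the radial sector, $L_+Z=-\dot\omega Q-2Q'/r^2$. Pairing with $Q'$, and using \eqref{LQ} and the choice of $\dot\omega$, we get $\int ZQ'dr=0$. Now apply Lemma~\ref{res}(2). The singularity $1/r$ of the right side at the origin has an exponentially small coefficient and is harmless. Finally, $\dot R=1-Z(R)/Q'(R)$.
\end{proof}

\subsection{The wall carries no mode}
With $\psi^\pm=F\pm G$, the equation $\cP(\nu)\psi=0$ becomes
\begin{equation}\label{FG}
(L_+-\nu^2)F=2\Omega\nu G,\qquad (L_--\nu^2)G=2\Omega\nu F .
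\end{equation}

\begin{lem}\label{wall}
Consider \eqref{FG} on the line, with $Q=P$, $\Omega^2=\frac{13}{16}$ and $0<\nu\le1+\Omega$. A solution with $F,G\in L^2(-\infty,0)$ and $F',G'\in L^2(0,\infty)$ is zero.
\end{lem}

\begin{proof}
Use $\sqrt3\xi/2$ as the variable, so that $y'=-y(1-y)$. Put $e=4\nu^2/3$ and $b=8\Omega\nu/3$, so that $b^2=13e/3$. The system is
\begin{gather*}
F''=(U_+-e)F-bG,\qquad G''=(U_--e)G-bF,\\
U_+=\tfrac14-3y+\tfrac{15}4y^2,\qquad U_-=\tfrac14-y+\tfrac34y^2 .
\end{gather*}
Since $\nu<2$, the coefficient matrix at $y=1$ has one negative eigenvalue and one positive eigenvalue $\beta^2$, with $\beta>0$. It satisfies
\begin{equation}\label{beta}
(\beta^2+e)(\beta^2+e-1)=b^2 .
\end{equation}
A nonzero solution in $L^2(-\infty,0)$ is thus $(1-y)^\beta$ times a function holomorphic at $y=1$.

\step{Step 1: $\nu\le1-\Omega$.}
Here $e<1/50$. Put $H=-G$, $\varrho=e/b=3b/13$ and $K=H-\varrho F$. At $-\infty$ we have $H/F\to b/(\beta^2+e)>\varrho$, so we may assume that $F,K>0$ there. Consider the largest half-line on which both stay positive.

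The functions $\phi_1=y^{1/2}(1-y)$ and $\phi_2=y^{1/2}$ solve $\phi_1''=U_+\phi_1$ and $\phi_2''=U_-\phi_2$. For $f_1=F/\phi_1$ and $f_2=H/\phi_2$ we obtain
\[
(\phi_1^2f_1')'=b\phi_1K>0,\qquad (yf_2')'=\phi_2(bF-eH)\le bf_1\,(1-y)' .
\]
Hence $f_1$ increases. Integrating the second relation twice gives $f_2\le bf_1(1-y)/y$, that is, $bF\ge yH\ge yK$. Since $U_+-U_-\le1$,
\[
K''=(U_--2e)K+\big(b-\varrho(U_+-U_-)-\varrho e\big)F\ge\big(U_-+\tfrac34y-2e\big)K\ge\big(\tfrac{11}{48}-2e\big)K .
\]
So $F$ and $K$ remain positive on the whole line, and $K$ is increasing and convex. This contradicts $K'\in L^2(0,\infty)$.

\step{Step 2: $\nu>1-\Omega$.}
At $y=0$ two exponents are imaginary and nonzero. The other two are $\pm a$, with $a\ge0$ and $a^2=\frac14-e+b$. The condition at $+\infty$ selects $y^a$ times a holomorphic function. The system is Fuchsian with singular points $0,1,\infty$. Therefore $(F,G)=y^a(1-y)^\beta(g_1,g_2)$, where $g_1,g_2$ are polynomials, both nonzero because $b\ne0$.

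Compare the leading powers as $y\to\infty$. The first equation gives $a+\beta+\deg g_1=\frac32$ if $\deg g_1\ge\deg g_2-1$. The second gives $a+\beta+\deg g_2=\frac12$ if $\deg g_2\ge\deg g_1-1$. The only possibility is that $g_2$ is constant and $a+\beta=\frac12$. The second equation then yields $bF/G=-b-\beta y$, and the formula for $a^2$ becomes $\beta^2-\beta=b-e$. Together with \eqref{beta} this gives $2b\beta=e$. Since $0<\beta\le\frac12$, we have $b-e\ge0$ and $\beta^2-\beta<0$, a contradiction.
\end{proof}

\section{Discrete spectrum of the linearized operator}

\subsection{Positivity}
For $p=(\Omega,0)$, let $\cL=\cA-\lambda(p)\cdot\cT+\cN'(\Phi_p)$. This operator is real-linear, and we complexify it. The number $i\nu$ is an eigenvalue exactly when $\cP(\nu)$ has a kernel. The flow of $\cL$ conserves the Hessian
\[
\fh(\bw)=\int_{\R^3}(L_+\operatorname{Re}w_1)\operatorname{Re}w_1+(L_-\operatorname{Im}w_1)\operatorname{Im}w_1+|w_2-i\Omega w_1|^2 .
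\]

\begin{lem}\label{pos}
Let $\epsilon$ be small. The generalized kernel of $\cL$ is spanned by the eight vectors $\cT\Phi_p$, $\partial_p\Phi_p$, and $\fh$ is coercive on its symplectic complement. The spectrum is imaginary, the nonzero eigenvalues are semisimple, and every eigenfunction with $\nu>0$ satisfies
\[
\cK:=-\la\partial_\nu\cP(\nu)\psi,\psi\ra>0 .
\]
A solution of \eqref{KG} that starts at a small distance $\alpha$ from $\Phi_p$ stays within $C\alpha$ of the orbit of $\Phi_p$.
\end{lem}

\begin{proof}
The charge $\Omega\|Q\|_{L^2}^2$ has negative derivative in $\Omega$, and the momentum of $\Phi_p$ is its energy times $v$. So charge and momentum are local coordinates for $p$, and the eight vectors span a symplectic space. The form $\fh$ has one negative direction, and its kernel is spanned by $\cT\Phi_p$. The vector $\partial_\Omega\Phi_p$ is negative for $\fh$ and is $\fh$-orthogonal to the symplectic complement. This gives coercivity, and orbital stability follows as in \cite{GSS}. On the complement, $\cL$ is skew-adjoint for $\fh$, and $\nu\cK$ is a positive multiple of the value of $\fh$ on the eigenvector.
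\end{proof}

\subsection{Monotonicity}
We measure the position of $\nu$ relative to the two thresholds by
\[
\varsigma=\frac{\nu}{1-\Omega}\quad(0<\nu\le1-\Omega),\qquad \varsigma=2+\frac{\nu-1}{\Omega}\quad(1-\Omega\le\nu\le1+\Omega).
\]
When $\varsigma$ is held fixed, $|\dot\nu|\lesssim h^2\nu$ and $|(\kappa_\pm^2)\dot{}\,|\lesssim h^2|\kappa_\pm^2|$. For a real bound state, $Y=r\psi$ solves
\[
-Y''+(\Lambda/r^2+M)Y=0,\qquad M=\operatorname{diag}(\kappa_+^2,\kappa_-^2)+\cW .
\]
With $\dot M$ computed at fixed $\varsigma$ and $c>0$ small, define
\[
\fd=\int\dot MY\cdot Y\,dr,\qquad \cG=\int|Y'|^2+\frac{\Lambda}{r^2}|Y|^2\,dr,\qquad \fn^2=\int e^{-c|\xi|}|Y|^2dr .
\]
Along a differentiable family of eigenfunctions, $\dot\nu$ equals $\fd/\cK$ plus the slope at fixed $\varsigma$. Thus $\dot\varsigma$ has the sign of $\fd$.

\begin{prop}\label{mono}
There is $R_0$ such that $\fd<0$ for every $R\ge R_0$, every $\ell$, and every bound state with $0<\nu\le1+\Omega$. More precisely, let $\Lambda\le R^{3/2}$ and $k=\nu+(\ell+1)h$.
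\begin{enumerate}
\item If $\nu$ is bounded below and $R$ is large, then $\fd\le-h\cG$ and $\int_0^R|Y|^2+\fn^2\lesssim\cG$.
\item If $k$ is small, then $\fd\le-h\nu\cK(1-Ck^{1/2})$. If also $\ell=0$, then $\nu\gtrsim h$.
\end{enumerate}
\end{prop}

\begin{proof}
Testing the equation with $rY'$, and testing each channel with a cutoff multiple of $Y^\pm$, we find
\begin{equation}\label{vir}
\int rM'Y\cdot Y=2\cG,\qquad \int_R^\infty|\kappa_\pm^2|\,|Y^\pm|^2\lesssim\cG+\fn^2 .
\end{equation}

\step{Step 1: $\Lambda\ge R^{3/2}$.}
Testing with $Y'$ gives $\mathcal I:=\int M'Y\cdot Y=2\Lambda\int|Y|^2r^{-3}$. Hence $\int_0^R|Y|^2+\fn^2\lesssim R^3\mathcal I/\Lambda$, and $2\cG=R\mathcal I+O(\fn^2)$. The nonconstant part of $\dot M+M'$ is $Z\partial_Q\cW$. By Lemma~\ref{Z} and \eqref{vir},
\[
\fd=-\mathcal I+O\Big(h^2\Big[\int_0^R|Y|^2+\fn^2+\cG\Big]\Big)=-\mathcal I\,\big(1+O(R/\Lambda+h)\big)<0 .
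\]

\step{Step 2: proof of (1).}
For $r\le R$ we have $M=M^*+O(e^{c\xi})$, where the constant matrix $M^*$ has a bounded inverse. Testing with a cutoff multiple of $\operatorname{sgn}(M^*)Y$ gives $\int_0^R|Y|^2\lesssim\cG+\fn^2$.

We claim that $\fn^2=o(\cG)$. Otherwise, normalize $\cG+\fn^2=1$ along a sequence on which $\fn\gtrsim1$. Since $|Y|\lesssim1+|\xi|^{1/2}$, a subsequence converges locally to a nonzero solution on the line. The limit lies in $L^2(-\infty,0)$ and its derivative lies in $L^2$, which contradicts Lemma~\ref{wall}.

The nonconstant part of $\dot M+hrM'$ is $\Xi\,\partial_Q\cW$. So $\fd=-2h\cG+O(h\fn^2+h^2\cG)$, and (1) follows.

\step{Step 3: distribution of the energy for small $k$.}
Write $F=-\delta Q'+w$ with $\int wQ'dr=0$, and $G=Qg$. Put
\[
T=\la L_-G,G\ra=\int Q^2(g'^2r^2+\Lambda g^2)\,dr,\qquad \Pi=\la L_+F,F\ra=S+\la L_+w,w\ra,
\]
where $S=(\Lambda-2)\delta^2\int Q'^2dr$ by \eqref{LQ}. The equations \eqref{FG} give
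\begin{equation}\label{equi}
T=\nu^2\|G\|^2+2\Omega\nu\la F,G\ra,\qquad \Pi=\nu^2\|F\|^2+2\Omega\nu\la F,G\ra .
\end{equation}
Let $\mathfrak E=T+\nu^2\|G\|^2+\la L_+w,w\ra+|S|$. Test the equation for $G$ with $Q\chi$, where $\chi$ rises from $0$ to $1$ on $[R-\frac1{2k},R-\frac1{4k}]$. The term containing $\delta$ has size $\nu R^2|\delta|$, and the others are $O(R(k\mathfrak E)^{1/2})$. So $\nu^2R^2\delta^2\lesssim k\mathfrak E$.

If $\ell=0$, then $S<0$. In this case testing with $Q$ gives $\la\nu G+2\Omega F,Q\ra=0$, whence $|S|\lesssim\delta^2\lesssim h\mathfrak E$. Subtracting the two identities in \eqref{equi} now shows, for all $\ell$, that
\begin{equation}\label{ET}
\mathfrak E\lesssim T,\qquad \nu^2\|F\|^2+\nu^2R^2\delta^2\lesssim kT,\qquad S\ge-ChT .
\end{equation}
For $\ell=0$ we also have $T=\nu\la\nu G+2\Omega F,G-g(R)Q\ra$. Poincar\'e's inequality bounds this by $C\nu RT$, so $\nu\gtrsim h$. It follows in every sector that $k^2\int_0^RG^2r^2dr\lesssim T$. The trace inequality then gives $k^2R^2g(R)^2\lesssim kT$.

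Let $\|\cdot\|_\eta$ be the norm with the additional weight $e^{\eta\xi}$. The region $r\le R/2$ contributes an exponentially small multiple of $T^{1/2}$ to these norms. We have
\begin{gather*}
(L_+-\nu^2)w=2\Omega\nu G+\delta\big((\Lambda-2)r^{-2}-\nu^2\big)Q',\\
r^2Q^2g'=\int_r^\infty\big(2\Omega\nu F+(\nu^2-\Lambda s^{-2})G\big)Q\,s^2ds .
\end{gather*}
Apply Lemma~\ref{res}(1) to the first line, Hardy's inequality to the second, and Poincar\'e's inequality to $g-g(R)$. Up to $O((kT)^{1/2})$, this gives
\[
\|w\|_\eta+\|w'\|_\eta\lesssim\nu\|G\|_\eta,\qquad \|Qg'\|_\eta\lesssim\nu\|w\|_\eta+k^2\|G\|_\eta,\qquad k\|G\|_\eta\lesssim k\|Qg'\|_\eta .
\]
Hence the wall and the exterior carry only a small part of the energy:
\begin{equation}\label{loc}
\|w\|_\eta^2+\|w'\|_\eta^2+\|Qg'\|_\eta^2+k^2\|G\|_\eta^2\lesssim kT .
\end{equation}
In particular, $k^2\|G\|^2\lesssim T$.

\step{Step 4: proof of (2).}
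Move the parameters along the branch for a time $t$, with $\varsigma$ fixed. The pair $(F,G)$ is a critical point of the quadratic form
\[
q=T+\Pi-\nu^2(\|F\|^2+\|G\|^2)-4\Omega\nu\la F,G\ra .
\]
Therefore $\fd/2$ is the derivative at $t=0$ of $q_t(F_t,G_t)$, for any differentiable family through $(F,G)$. We dilate the interior and keep the shape of the wall. With $s=1+th$ and $\tilde Q_t(r)=Q_t(sr)$, set
\[
G_t(sr)=s\tilde Q_t(r)g(r),\qquad F_t(sr)=-\delta\tilde Q_t'(r)+w(r).
\]
Then $\partial_t\tilde Q_t=\Xi$ at $t=0$, and
\begin{gather*}
T_t=s^3\!\int\tilde Q_t^2(g'^2r^2+\Lambda g^2)dr,\qquad \|G_t\|^2=s^5\|\tilde Q_tg\|^2,\qquad \la F_t,G_t\ra=s^4\la w-\delta\tilde Q_t',\tilde Q_tg\ra,\\
\Pi_t=s^2\delta^2(\Lambda-2)\!\int Q_t'^2dr-2s\delta(\Lambda-2)\!\int\tilde Q_t'w\,dr+\la L_{+,t}\,w(\cdot/s),w(\cdot/s)\ra .
\end{gather*}
In the last term the derivatives and the angular part scale like $s$, and the potential scales like $s^3$. In the first term of $\Pi_t$, the integral has derivative $2\int Q'Z'dr=O(h^2)$.

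By Lemma~\ref{Z}, \eqref{ET} and \eqref{loc}, all terms containing $\Xi$, $\dot\omega$ or $\dot\nu$ are $O(hk^{1/2}T)$, and so is the derivative of $\nu^2\|F_t\|^2$. Two of these terms need comment. In $\nu\delta\int(Q\Xi)'gr^2dr$ we integrate by parts and use $k\|G\|\lesssim T^{1/2}$. In $\delta(\Lambda-2)\int\Xi'w\,dr$ we use $\int_0^R|w|dr\le R^{1/2}\|w/r\|\lesssim(RT/(\Lambda+1))^{1/2}$. The powers of $s$ give
\begin{align*}
\fd/2&\le h\big[3T+3(\Pi-S)+2S-5\nu^2\|G\|^2-16\Omega\nu\la F,G\ra\big]+O(hk^{1/2}T)\\
&=-h(2T+S)+O(hk^{1/2}T),
\end{align*}
where the second line uses \eqref{equi}. Since $\nu\cK=4T+4\nu^2\|F\|^2$, this proves (2). Step 1 and the statements (1), (2) cover all bound states.
\end{proof}

\subsection{Branches}
From now on $R>R_0$.

\begin{prop}\label{branch}
Every internal mode lies on an analytic branch $\nu(\omega)$ that continues up to $\omega=\frac3{16}$. Along it $\varsigma$ decreases, and $\nu\lesssim h$ as $R\to\infty$. There are countably many branches.
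\end{prop}

\begin{proof}
For real $\omega$ all eigenvalues of $\cL$ are imaginary, so their Puiseux expansions are Taylor series. Eigenvectors can be chosen locally analytic as well. By Proposition~\ref{mono}, $\varsigma$ decreases, and the branch cannot reach the threshold. It cannot reach $0$ at finite $R$, because the generalized kernel has constant dimension.

If $\nu$ stayed bounded below, then \eqref{vir} and Proposition~\ref{mono}(1) would give $\cK\lesssim\cG$. Then $\dot\varsigma\le-ch$, which is impossible since $\dot R\approx1$. So $\nu\to0$, and Proposition~\ref{mono}(2) gives $(\log\nu R)\dot{}\le Chk^{1/2}$. This implies first that $\nu\lesssim h^{1/2}$, and then that $\nu R$ is bounded. Finally, each branch is present at some rational $\omega$.
\end{proof}

For $0<\nu<1+\Omega$, let $J$ be the solution in the sector $\ell$ with the fastest decay, $rJ\sim(0,e^{-\kappa_-r})$. It solves a Volterra equation from infinity whose kernel is entire in $\kappa_+^2$. Hence $J$ is analytic in $(\omega,\nu)$, also across $\nu=1-\Omega$. Let $\phi_1,\phi_2$ be an analytic basis of the solutions regular at the origin, and let $d_i$ be the Wronskian of $rJ$ and $r\phi_i$. Then $J$ is regular exactly when $d_1=d_2=0$.

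\begin{prop}\label{emb}
Either bound states with $\nu\ge1-\Omega$ occur for only countably many $\omega$, or there is a branch of internal modes with eigenfunction $J$.
\end{prop}

\begin{proof}
Fix $\ell$. For $\nu>1+\Omega$ both channels oscillate, and there is no bound state. At each threshold, bound states correspond to the zeros of analytic functions of $\omega$. If these zeros were not isolated, there would be an analytic family of bound states with $\varsigma$ constant. Differentiating the equation would give $\fd=0$, which contradicts Proposition~\ref{mono}.

Between the thresholds a bound state is a multiple of $J$. At a common zero of $d_1$ and $d_2$, write $J=c_1\phi_1+c_2\phi_2$. Then $\partial_\nu(c_1d_1+c_2d_2)=\pm\cK\neq0$. So near any point that is not isolated, the common zero set is an analytic graph $\nu(\omega)$.

Suppose that such a graph exists. Along it $\varsigma$ decreases, so by the same local argument it continues up to $\omega=\frac3{16}$. If it stayed in $\nu\ge1-\Omega$, the Volterra equation would give $\int_R^\infty|Y^+|^2\lesssim\fn^2$. With \eqref{vir} we would again have $\cK\lesssim\cG$ and $\dot\varsigma\le-ch$. So the graph enters the gap, and $J$ is an internal mode there.
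\end{proof}

\section{Harmonics of an internal mode and the Fermi Golden Rule}

\subsection{Fluid variables}
Fix a branch $(\nu,\ell)$, an integer $N\ge1$, and a sequence $R\to\infty$ along which $\cP(a\nu)$ is invertible in the sector $a\ell$ for $2\le a\le N$. We pass to subsequences freely. We solve \eqref{harm} up to order $N$ and absorb $\Upsilon^\ell$ into $\zeta$. The spherical Laplacian then acts on $\zeta^a$ as $-\Lambda_a$, where $\Lambda_a=a\ell(a\ell+1)$. Put $\theta=\nu/h\lesssim1$.

Write $\Psi^\pm=Ae^{\pm\varphi}$ as formal series, and let $\Box=\Delta+D^2$. Then \eqref{harm} becomes
\begin{gather}
-\Box A+(\omega+f(A^2))A=XA,\qquad X=2\Omega D\varphi+(D\varphi)^2+\nabla\varphi\cdot\nabla\varphi,\label{B}\\
D\big(A^2(\Omega+D\varphi)\big)+\operatorname{div}(A^2\nabla\varphi)=0 .\label{C}
\end{gather}
Let $\chi(r)$ rise from $0$ to $1$ on $[R/4,R/2]$. Decompose
\[
A=A^0+w,\qquad A^0=Q(r-\chi\delta),\qquad \delta=\sum_{a\ge1}\delta_a\zeta^a,\qquad \int w_aQ'dr=0 .
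\]
This determines the numbers $\delta_a$ recursively. The series $\delta$ is the displacement of the wall. Set
\[
\fm_a=|\delta_a|+\theta^{-1}\sup|\varphi_a|/\varpi,\qquad \mathfrak w=\max_{b\le a}\sup e^{-c|\xi|}|w_b| .
\]
For large $R$ these quantities are finite, since $\kappa_\pm(a\nu)\to\sqrt3/4$. At order $a$ we write $\fm=\fm_1$ if $a=1$, and $\fm=1+\fm_a$ otherwise. Let $\rho(X)$ be the solution of $\omega+f(\rho)=X$ with $\rho(0)=(Q^*)^2$. In the limit, $\rho'(0)=2$ and $\rho''(0)=-16$.

\begin{lem}\label{est}
If $a\ge2$, assume that $h\lesssim\theta^2$, and that $\fm_b\lesssim1$ for all $b<a$ and all $\eta$. Then the coefficients of order $a$ satisfy
\begin{align}
&|w|\lesssim(h\theta^2+h^2)\fm Q\varpi,\label{E1}\\
&\partial_r\varphi=\Omega D\delta+O(h^2\theta\fm\la\xi\ra\varpi)&&(r\ge R/2),\label{E2}\\
&D\big(\rho(X)(\Omega+D\varphi)\big)+\operatorname{div}(\rho(X)\nabla\varphi)=O(h^4\theta\fm)&&(r\le R-\log^2R),\label{E3}
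\end{align}
and $|\partial^\beta\varphi|\lesssim\theta h^{|\beta|}\fm$ in the last region. Moreover,
\begin{equation}\label{E4}
\int_{R/2}^\infty X\,\partial_r(A^0)^2dr=2\sigma\big(D^2+(2-\Lambda_a)h^2\big)\delta+o(h^2\fm)+O(h\mathfrak w).
\end{equation}
\end{lem}

\begin{proof}
We argue by induction on $a$. Products of lower-order terms are estimated with a smaller $\eta$. For $r\ge R/2$, the left side of \eqref{B} at $A=A^0$ equals
\begin{equation}\label{resid}
Q'(r-\delta)\Big(\Box\delta+\frac2{r-\delta}-\frac2r\Big)-Q''(r-\delta)\big((D\delta)^2+\nabla\delta\cdot\nabla\delta\big).
\end{equation}
For $r\le R/2$ it is exponentially small. Thus $(L_+-a^2\nu^2)w_a=O((h\theta^2+h^2)\fm Q\varpi)$, and Lemma~\ref{res}(2) gives \eqref{E1}.

For $r\ge R/2$ we have $D(A^0)^2=-D\delta\,\partial_r(A^0)^2$. So by \eqref{C}, the relative flux $j=A^2\partial_r\varphi-\Omega(A^0)^2D\delta$ satisfies
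\[
r^{-2}\partial_r(r^2j)=O(h^2\theta\fm Q^2\varpi).
\]
Integrating from infinity gives \eqref{E2}.

For $r\le R-\log^2R$, the difference $A^0-Q^*$ is smaller than any power of $h$. In the variable $r/R$, equation \eqref{C} is a Poisson equation for $\varphi_a$, and \eqref{B} is an equation for $w_a$ with principal part $-h^2\Delta+V_+$, where $V_+\approx\frac34$. Interior estimates show that each derivative of $\varphi_a$ and $w_a$ gains a factor $h$ on $r\le3R/4$. For $r\ge R/2$ the same follows from \eqref{E2}, by differentiating the two ordinary differential equations in turn. Hence $\Box A=O(h^3\fm)$ and $A^2=\rho(X)+O(h^3\fm)$, with the same gain for derivatives. This gives \eqref{E3}.

Finally, multiply \eqref{B} by $2Q'(r-\delta)$ and integrate in $r$. The term \eqref{resid} gives the main term of \eqref{E4}, because $\int Q'Q''dr$ is negligible. After an integration by parts, the terms containing $w$ are $O(h\mathfrak w)$, since $Q'$ solves the linearized equation up to $O(h)$.
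\end{proof}

The linear part of \eqref{E3} is $\rho(0)(\Delta+c_R^{-2}D^2)\varphi$, where $c_R^{-2}=1+2\Omega^2\rho'(0)/\rho(0)$. So $c_R$ tends to the sound speed $c_s=\sqrt3/4$. The nonlinear terms are $O(h^3\theta^3)$. Let
\[
\varkappa=\lim\theta/c_s,\qquad \tau=\lim h/\theta^2\in[0,\infty],\qquad d=\lim\delta_a/\fm,\qquad \Theta(s)=\lim\frac{\varphi_a(Rs)}{\theta\fm}.
\]
The convergence is uniform on $[0,1]$, and by \eqref{E2} we have $|d|+\sup|\Theta|=\lim\fm_a/\fm$. The left side of \eqref{E4} equals $-2\Omega\rho(0)a\nu\varphi_a(R)+O(h^2\theta^2\fm)$. If $\tau<\infty$, we conclude that $\Theta$ is regular in the sector $a\ell$ of the unit ball and solves
\begin{equation}\label{lim}
\Delta\Theta+a^2\varkappa^2\Theta=0,\qquad \Theta'(1)=\Omega ad,\qquad \Omega\rho_*a\,\Theta(1)=\sigma\tau(\Lambda_a-2)d .
\end{equation}
The first two relations also hold if $\tau=\infty$.

\subsection{The first harmonic and the nonradial modes}
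Let $j_\ell$ denote the spherical Bessel function.

\begin{lem}\label{first}
We have $h\lesssim\theta^2$, $\fm_1\lesssim|\delta_1|$ and $\varphi_1(R)=o(|\delta_1|)$. For large $R$ the eigenvalue is simple in its sector. One of the following holds:
\begin{enumerate}
\item {\rm(acoustic mode)} $\varkappa>0$ and $j_\ell(\varkappa)=0$;
\item {\rm(capillary mode)} $\varkappa=0$, $\ell\ge2$, and $R^3\nu^2\to\sigma\ell(\ell-1)(\ell+2)/(\Omega^2\rho_*)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $a=1$, so that $(\Theta,d)\ne0$. If $\ell=0$, then $\varkappa>0$ by Proposition~\ref{mono}(2). If $\ell=1$, pair the first equation of \eqref{FG} with $Q'$. By \eqref{LQ} we get $2\Omega\la Q\varphi_1,Q'\ra=-\nu\la F,Q'\ra$, so $\Theta(1)=0$ whatever $\tau$ is. Then $\varkappa=0$ would force $\Theta=0$ and $d=0$. If $\ell\ge2$ and $\tau=\infty$, then \eqref{E4} gives $d=0$, and the harmonic function $\Theta$ vanishes.

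So $\tau<\infty$ in all cases. Solving \eqref{lim} gives the two alternatives and shows that $d\ne0$. In the first case $\Theta(1)=0$, and in the second $\theta\to0$. Since $\delta_1\ne0$ for every eigenfunction when $R$ is large, the eigenvalue is simple.
\end{proof}

We normalize $\delta_1=1$ from now on.

\begin{lem}\label{nonrad}
For two different nonradial branches, the functions $\nu/\ell$ are different. If $\ell\ge1$, then $\fm_a\to0$ for $2\le a\le N$.
\end{lem}

\begin{proof}
We first claim that $j_\ell(\ell t)=j_{\ell'}(\ell't)=0$, with $t>0$ and $\ell,\ell'\ge1$, implies $\ell=\ell'$. The zeros of $j_\ell$ solve $e^{2iz}=q_\ell(z)$, where $q_\ell\in\mathbb Q(i)(z)$ is the quotient of the polynomial parts of the two spherical Hankel functions, up to sign. By the differential equation and the Wronskian relation, $q_\ell$ has exactly $\ell$ zeros, all simple. Lindemann's theorem shows that $t$ is transcendental. Therefore $q_\ell(\ell t)^{\ell'}=q_{\ell'}(\ell't)^{\ell}$ is an identity of rational functions, and the orders of the zeros give $\ell=\ell'$.

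Also, $(\ell-1)(\ell+2)/\ell$ is strictly increasing. By Lemma~\ref{first}, two branches with the same $\nu/\ell$ thus have the same $\ell$, and they coincide. The same two facts show that \eqref{lim} has only the zero solution when $a\ge2$. Induction on $a$ gives $\fm_a\to0$.
\end{proof}

\subsection{The radial modes}
If $\ell=0$, then $\varkappa=n\pi$ for an integer $n\ge1$, and \eqref{lim} has a nonzero solution for every $a$. We need one more order.

\begin{lem}\label{rad}
Two different radial branches have a nonconstant ratio. If $\ell=0$, then $\fm_a\lesssim1$ and $\varphi_a(R)\to0$ for $a\le N$. The limits of the $\delta_a$ satisfy
\begin{equation}\label{rec}
\delta_a=-\sum_{b+b'=a}K_{bb'}\,\delta_b\delta_{b'}\quad(a\ge2),\qquad K_{bb'}>4 .
\end{equation}
\end{lem}

\begin{proof}
We use induction on $a$. Put $k=n\pi h$ and $s_b(r)=\sin(bkr)/(hr)$, and define $\mu=o(1)$ by $\nu=c_Rk(1+\mu)$. By \eqref{lim}, for $b\le a$ and $r\le R$,
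\begin{equation}\label{lead}
\varphi_b=\Omega c_s(-1)^{bn}\delta_bs_b+o(\fm).
\end{equation}
For $b<a$ the error is $o(1)$, and after differentiation it is $o(h)$ for $r\le R-\log^2R$. In particular, $\varphi_a(R)=o(\fm)$, and $\fm\lesssim1+|\delta_a|$.

\step{Step 1: the wall.}
Near the wall, $w_a/(h\fm)$ converges to a solution of the homogeneous limiting equation in Lemma~\ref{res}. The limit is orthogonal to $P'$, so it vanishes. Thus $\mathfrak w=o(h\fm)$. By \eqref{E2},
\[
X=2\Omega D\varphi(R)+2\Omega^2\xi D^2\delta+\Omega^2(D\delta)^2+o(h^2\fm\la\xi\ra^2\varpi).
\]
Since $(P^2)'$ is even, \eqref{E4} becomes
\begin{equation}\label{dyn}
\rho_*\big[2\Omega D\varphi(R)+2\Omega^2\delta D^2\delta+\Omega^2(D\delta)^2\big]=-2\sigma(D^2+2h^2)\delta+o(h^2\fm).
\end{equation}
In particular, $\varphi_a(R)=O(h\fm)$.

\step{Step 2: the interior.}
Up to $o(h^3\fm)$, the nonlinear part of \eqref{E3} is
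\[
\Omega D\big(2(\partial_r\varphi)^2-20(D\varphi)^2\big)+4\Omega\operatorname{div}(D\varphi\nabla\varphi).
\]
Insert \eqref{lead} and symmetrize in $b,b'$. The coefficient of $\delta_b\delta_{b'}$, where $b+b'=a$, is
\[
(-1)^{an}\Omega^3c_s^2a\nu\big(4s_b's_{b'}'-\tfrac{23}4bb'k^2s_bs_{b'}\big).
\]
Green's formula gives $\int_0^Rs_b's_{b'}'s_ar^2dr=-bb'k^2\int_0^Rs_bs_{b'}s_ar^2dr$. The last integral equals $R^3I_{bb'}$, where
\[
I_{bb'}=\tfrac14\big[\operatorname{Si}(2\pi nb)+\operatorname{Si}(2\pi nb')-\operatorname{Si}(2\pi na)\big]>0.3 .
\]
The bound holds because $1.41<\operatorname{Si}(2\pi m)<\pi/2$ for all integers $m\ge1$.

Now test \eqref{E3} with $s_a$ on $r\le R-\log^2R$. By \eqref{E2}, the boundary term may be evaluated at $r=R$, where $s_a=0$. We obtain
\begin{equation}\label{green}
\varphi_a(R)=an\pi\mu\,\Omega c_s\delta_a-\frac{39}{4\rho_*}\Omega^3c_s^2n\pi\nu\sum_{b+b'=a}bb'I_{bb'}\delta_b\delta_{b'}+o((h+|\mu|)\fm).
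\end{equation}

\step{Step 3: matching.}
For $a=1$, the relations \eqref{dyn} and \eqref{green} give $\mu=O(h)$ and
\begin{equation}\label{mu}
2\Omega^2\rho_*\,\mu/h+2\sigma\to-4\sigma/(c_sn\pi)^2 .
\end{equation}
Two radial branches with a constant ratio have the same $\mu$. By \eqref{mu} they have the same $n$, so they coincide.

For $a\ge2$, insert \eqref{green} and \eqref{mu} into \eqref{dyn}. This gives \eqref{rec} up to $o(\fm)$, with
\[
K_{bb'}=\frac{\Omega^2c_s^2n^2\pi^2}{4\sigma(a^2-1)}\Big[\tfrac{39}2\Omega^2c_s^2n\pi\,abb'I_{bb'}-\rho_*(a^2-bb')\Big].
\]
Hence $\delta_a$ and $\fm$ are bounded, and the induction closes. It remains to bound $K_{bb'}$. Since $bb'\ge a-1$, we have $\rho_*(a^2-bb')\le\frac98abb'$. Also $\frac{39}2\Omega^2c_s^2\pi I_{bb'}>2.7$, so the bracket exceeds $\frac32abb'\ge a^2-1$. Finally, $\Omega^2c_s^2\pi^2/(4\sigma)=13\pi^2/(16\sqrt3)>4$.
\end{proof}

\subsection{The tail and its analytic continuation}

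\begin{prop}\label{tail}
For large $R$, the limit of $re^{\kappa_+(N\nu)r}\Psi_N^+(r)$ as $r\to\infty$ is nonzero.
\end{prop}

\begin{proof}
By Lemmas \ref{est}--\ref{rad}, we have $|\Psi_a^\pm|\lesssim Q\varpi$. Moreover, $\Psi^+(R+\xi)\to P(\xi-\delta)$ locally uniformly, coefficient by coefficient, where $\delta$ now denotes the limiting series.

The nonlinearity in \eqref{harm} is at least cubic. So $Y=hr\Psi_N^+$ solves
\[
-Y''+(\kappa_+^2+\Lambda_N/r^2)Y=O(e^{-\sqrt3\xi/2})\qquad(\xi\ge0),
\]
uniformly in $R$. If the limit in the statement vanished along a sequence, the Volterra equation would give $|Y|\lesssim e^{-\sqrt3\xi/2}$ uniformly. Since $P(\xi)\sim\frac{\sqrt3}2e^{-\sqrt3\xi/4}$, the coefficient of $\zeta^N$ in $\exp(\sqrt3\delta/4)$ would then be zero.

If $\ell\ge1$, then $\delta=\zeta$, and this coefficient is positive. If $\ell=0$, put $\tilde\delta(\zeta)=-\delta(-\zeta)$. By \eqref{rec}, $\tilde\delta$ has positive coefficients, and $\tilde\delta^2\le\tilde\delta/4$ coefficientwise. The coefficient of $\zeta^N$ in $\exp(-\sqrt3\tilde\delta/4)$ is therefore an alternating sum with strictly decreasing terms. It is not zero.
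\end{proof}

\begin{prop}\label{fgr}
Fix a branch and $N\ge2$. Outside a countable set of $\omega$, if $(N-1)\nu<1-\Omega<N\nu$, then \eqref{harm} has a unique exponentially decaying solution at the orders $2\le a<N$, and none at order $N$.
\end{prop}

\begin{proof}
By Proposition~\ref{branch}, the condition $(N-1)\nu<1-\Omega$ defines an interval $I$ with right endpoint $\frac3{16}$. On $I$ we have $N\nu<1+\Omega$. By Lemmas \ref{nonrad} and \ref{rad}, $a\nu$ is not a branch in the sector $a\ell$ when $a\ge2$. So $\cP(a\nu)$ is invertible in that sector for all but countably many $\omega$ with $a\nu<1-\Omega$. Analytic Fredholm theory in exponentially weighted spaces shows that $\Psi_2,\dots,\Psi_{N-1}$ are meromorphic on $I$. The source $\Sigma_N$ decays at any rate below $3\kappa_+((N-1)\nu)$.

At the frequency $N\nu$, in the sector $N\ell$, put $\psi^*=d_2\phi_1-d_1\phi_2$. This solution is regular and analytic in $\omega$. Its Wronskian with $J$ vanishes, so it has no component that grows like $e^{\kappa_-r}$. Its exponential growth rate is thus at most $\operatorname{Re}\kappa_+(N\nu)$, locally uniformly for complex $\omega$. It follows that
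\[
\Gamma(\omega)=\int_0^\infty\Sigma_N\cdot\psi^*\,r^2dr
\]
is meromorphic on all of $I$, including the point where $N\nu$ crosses the threshold.

Let $R$ be large, with $\cP(a\nu)$ invertible for $2\le a\le N$. Then $\psi^*\ne0$ and $\psi^*\notin L^2$, so $r\psi^{*+}$ grows like a nonzero multiple of $e^{\kappa_+r}$. By Green's formula, $\Gamma$ is a nonzero multiple of the limit in Proposition~\ref{tail}. Hence $\Gamma\not\equiv0$.

When $N\nu>1-\Omega$, the function $\psi^*$ is bounded. An exponentially decaying solution at order $N$ would then give $\Gamma(\omega)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spec}]
Proposition~\ref{tail} with $N=1$ excludes the second alternative of Proposition~\ref{emb}. This proves (1). In particular, the thresholds are regular, so the eigenvalues do not accumulate there and are finite in number.

To count them, let $\nu$ increase from $0$ to $(1-\Omega)/2$. Initially the self-adjoint operator $\cP(\nu)$ has five nonpositive eigenvalues. At the end the interior matrix $M^*$ has an eigenvalue below $-c$, so test functions in the ball of radius $R/2$ give $\gtrsim R^3$ negative eigenvalues. Each new one has crossed zero on the way.

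By Lemmas \ref{first}, \ref{nonrad} and \ref{rad}, the remaining assertions in (2) fail only on the zero sets of countably many nonzero analytic functions. Here we also use that $\nu_j\to0$, while $1-\Omega$ does not. Part (3) is Proposition~\ref{fgr}. We let $\mathcal E$ be the union of all these countable sets.
\end{proof}

\section{Damping of the internal modes}

Fix $p_0$ as in Theorem~\ref{main}. Let $\cL$ and $\fh$ refer to $p_0$, let $P_d$ be the projection onto the discrete spectrum of $\cL$, and put $P_c=1-P_d$. We write $\cH_\pm=\la x\ra^{\mp2}\cH$. A dot now denotes the time derivative.

\subsection{The refined profile}
Let $z=(z_j)$, where $z_j$ is a complex spherical harmonic of degree $\ell_j$. Consider a monomial of degree $m_j$ in $z_j$ and $m_j'$ in $\bar z_j$. Its \emph{frequency} is $E=\sum(m_j-m_j')\nu_j(\Omega)$, and its \emph{weight} is $\sum(m_j+m_j')\nu_j(\Omega_0)$. By Theorem~\ref{spec}(2), two frequencies that agree at $\Omega_0$ agree nearby. Put
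\[
\varrho(z)=\sum_j|z_j|^{1/\nu_j(\Omega_0)},\qquad E_*=2(1-\Omega_0).
\]
Let $\cX_1$ be the vector field $\dot p=0$, $\dot z_j=i\nu_j(\Omega)z_j/\gamma$.

\begin{prop}\label{prof}
There are polynomials $\Phi$, $\lambda$, $S_E$ in $(z,\bar z)$, and a polynomial vector field $\cX=\cX_1+\cX_2$ on the space of $(p,z)$, all smooth in $p$ near $p_0$, with the following properties.
\begin{enumerate}
\item $\Phi(p,0)=\Phi_p$ and $\lambda(p,0)=\lambda(p)$. The linear part of $\Phi$ consists of the boosted internal modes, and all its coefficients are smooth and decay exponentially. The field $\cX_2$ preserves the frequency of a monomial and raises its degree.
\item $S_E$ is defined for the frequencies with $1-\Omega_0<|E|\le E_*$. It has frequency $E$ and vanishes to second order at $z=0$. It takes values in a fixed finite-dimensional space $\mathcal V_E$ of smooth, exponentially decaying functions. No nonzero element of $\mathcal V_E$ has an outgoing solution for $\cP(E)$ with zero amplitude.
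\item Put $S=(0,\sum_ES_E)$ and $|S|=\sum_E|S_E|$. As $(p,z)\to(p_0,0)$,
\begin{equation}\label{nf}
\cA\Phi+\cN(\Phi)-\lambda\cdot\cT\Phi-\cX\Phi=S+o(|S|)\quad\text{in }\cH_+,\qquad |S|\gtrsim\varrho(z)^{E_*}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
\step{Step 1: construction.}
We treat $u$ and $\bar u$ as independent, and determine the monomials of weight at most $E_*$ by induction on the degree. Define
\[
(\mathcal M_E\psi)^\pm(x)=e^{-i(E\pm\Omega)\gamma v\cdot x}\psi^\pm(x_v).
\]
Both components of a coefficient of frequency $E$ will have the form $\mathcal M_E\psi$, where $\psi$ is smooth, decays exponentially, and involves finitely many sectors. This form is preserved by $\cN$, $\cA$, $\cT$ and $\partial_p$, with a small loss in the decay rate.

Let $\cL_p$ be the linearization at $\Phi_p$. At each stage we must invert $\cL_p-iE/\gamma$ on a known term of this form. Eliminate the second component. By Lorentz invariance, the operator then becomes $\mathcal M_E\cP(E)\mathcal M_E^{-1}$. There are three cases.

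If $|E|<1-\Omega_0$ and $iE$ is not an eigenvalue, we invert directly.

If $E=0$ or $E=\pm\nu_j$, we require the new coefficient to lie in the kernel of the spectral projection of $\cL$ at $iE$. The obstruction is absorbed by the tangent vectors $\cT\Phi_p$, $\partial_p\Phi_p$, $\partial_z\Phi(p,0)$, $\partial_{\bar z}\Phi(p,0)$ of that frequency. This defines new terms of $\lambda$ and $\cX_2$. The resulting linear problem is bijective at $p_0$, hence nearby.

If $|E|>1-\Omega_0$, one channel is open and the other is closed. On finitely many sectors, and in a space with a small exponential weight, $\cP(E)$ is Fredholm. It is injective by Theorem~\ref{spec}(1). We choose a rotation-invariant complement $\mathcal V_E$ of its range, which remains a complement for $\Omega$ near $\Omega_0$. The obstruction $(0,\mathcal M_ES_E)$ is left in the equation. An outgoing solution with zero amplitude decays exponentially, which gives (2).

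These choices are compatible with complex conjugation, and at $v=0$ they commute with rotations. The field $\cX_2$ does not lower weights. So the left side of \eqref{nf} equals $S+O(|p-p_0||S|)+O(\varrho^{E_*+c})$, and only the lower bound on $|S|$ remains to be proved.

\step{Step 2: reduction to one highest-weight vector.}
For $E>0$, let $S_E^h(z)$ be the part of $S_E(p_0,z)$ that does not contain $\bar z$. Its monomials have weight $E$, and the other monomials of $S_E$ have larger weight. By homogeneity and compactness, it suffices to show that the $S_E^h$ have no common zero $z\ne0$.

The set of common zeros is closed. It is invariant under complexified rotations, and under the maps $z_j\mapsto e^{s\nu_j(\Omega)}z_j$ for $s\in\R$ and $\Omega$ near $\Omega_0$. Suppose that it contains $z\ne0$. After a rotation, every nonzero $z_j$ has a nonzero component along $\Upsilon^{\ell_j}$.

Let $\beta$ be the largest value of $\ell_j/\nu_j$ among these $j$. Multiply the component of $z_j$ with azimuthal number $m$ by $e^{s(m-\beta\nu_j)}$, and let $s\to+\infty$. If $\beta>0$, Theorem~\ref{spec}(2) shows that the limit is a nonzero multiple of $\Upsilon^{\ell_j}$ in a single mode.

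If $\beta=0$, only radial modes occur. Choose $\Omega$ such that their ratios $\nu_j(\Omega)/\nu_j(\Omega_0)$ are distinct, and let $\beta'$ be the largest ratio that occurs. Multiplying $z_j$ by $e^{s(\nu_j(\Omega)-\beta'\nu_j(\Omega_0))}$ again isolates a single mode.

In both cases, all $S_E^h$ vanish on a line $z_j=\zeta\Upsilon^{\ell_j}$. Restrict the holomorphic part of the construction to this line. By equivariance, the coefficient of $\zeta^a$ is a highest-weight vector of weight $a\ell_j$. The corrections to $\lambda$ and $\dot p$ have frequency zero, so they do not contribute. A correction to $\dot z_i$ would require $\nu_i=a\nu_j$ and $\ell_i=a\ell_j$, which Theorem~\ref{spec}(2) excludes. Since $N_j\nu_j\le E_*$, we obtain an exponentially decaying solution of \eqref{harm} up to order $N_j$. This contradicts Theorem~\ref{spec}(3).
\end{proof}

\subsection{Linear estimates}
Put $\lambda_0=\lambda(p_0)$ and $\mathcal V=\cN'(\Phi_{p_0})$. On a time interval $[0,t_1]$, let
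\[
\|\bw\|_{\mathcal S}=\|\bw\|_{L^\infty\cH\cap L^2\cH_-}+\|w_1\|_{L^3L^6\cap L^5L^{10}} .
\]

\begin{lem}\label{lin}
Let $\sup|\dot\vartheta-\lambda_0|$ be small. Suppose that $P_d\bw=0$ and
\[
\dot\bw=(\cA-\dot\vartheta\cdot\cT+\mathcal V)\bw+P_cS+F .
\]
Put $e=\|\bw(0)\|_\cH+\|F\|_{L^1\cH+L^2\cH_+}$ and $\bw^0(t)=\int_0^te^{(t-s)\cL}P_cS(s)\,ds$. Then, for every fixed $g\in\cH_+$,
\[
\|\bw\|_{\mathcal S}\lesssim e+\|S\|_{L^2\cH_+},\qquad \|(\bw-\bw^0,g)_\cH\|_{L^2_t}\lesssim e+o(1)\|S\|_{L^2\cH_+}.
\]
The constants do not depend on $t_1$, and $o(1)\to0$ as $\sup|\dot\vartheta-\lambda_0|\to0$. The resolvent of $\cL$ on the range of $P_c$ has bounded, continuous boundary values $\cH_+\to\cH_-$ on the imaginary axis.
\end{lem}

\begin{proof}
If $|\vartheta'|\le|t|/2$, then
\begin{equation}\label{dec}
\|e^{t\cA-\vartheta\cdot\cT}\|_{\cH_+\to\cH_-}\lesssim\la t\ra^{-3/2}.
\end{equation}
For frequencies below $2$ this is the dispersive estimate. For higher frequencies the phase is not stationary, and two integrations by parts suffice.

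The free Strichartz estimates \cite{GV,IMN} are not affected by phases and translations. Combine them with \eqref{dec}, a $TT^*$ argument and the Christ--Kiselev lemma \cite{CK}. We find that the flow of $\cA-\dot\vartheta\cdot\cT$ maps $\cH$ into $\mathcal S$, and that its Duhamel operator $\cR_\vartheta$ maps $L^1\cH+L^2\cH_+$ into $\mathcal S$. Let $\cR_0$ be the Duhamel operator for $\dot\vartheta=\lambda_0$.

Put $\mathcal B=\mathcal V-P_d$. This operator is bounded from $\cH_-$ to $\cH_+$, and compact from $\cH$ to $\cH_+$. So $\mathcal B\cR_0$ is convolution with an integrable kernel of compact operators on $\cH_+$. Its Laplace transform $\hat k(s)$ is continuous on $\operatorname{Re}s\ge0$ and tends to zero at infinity.

We claim that $1-\hat k(s)$ is injective. An element of its kernel gives a solution of $(s-\cL+P_d)\psi=0$ that is square integrable, outgoing, or a threshold solution. Applying $P_d$ shows that $P_d\psi=0$. Off the continuous spectrum it follows that $\psi=0$. On the continuous spectrum, all open channels carry flux of the same sign, so their amplitudes vanish. Every sector of $\psi$ is then zero or a bound state, and Theorem~\ref{spec}(1) gives $\psi=0$.

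By the Fredholm alternative and Plancherel's theorem, $1-\mathcal B\cR_0$ has a bounded causal inverse on $L^2\cH_+$. This also gives the assertion about the resolvent.

By compactness, \eqref{dec}, dominated convergence and Schur's test, $\mathcal B(\cR_\vartheta-\cR_0)$ has norm $o(1)$ on $L^2\cH_+$. The same holds with $\mathcal B$ replaced by $(\cdot,g)_\cH$. Since $\mathcal V\bw=\mathcal B\bw$, Duhamel's formula gives
\[
\bw=\cR_\vartheta(1-\mathcal B\cR_\vartheta)^{-1}P_cS+O_{\mathcal S}(e),\qquad \bw^0=\cR_0(1-\mathcal B\cR_0)^{-1}P_cS .
\]
Both estimates follow.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Equation \eqref{KG} is locally well posed in $\cH$, and a solution continues as long as its norm in $L^3L^6\cap L^5L^{10}$ is finite; see \cite{IMN}. Below, $o(1)$ refers to $\alpha\to0$ and is uniform in the time $t_1$.

\step{Step 1: modulation.}
The differential of $(\vartheta,p,z)\mapsto e^{\vartheta\cdot\cT}\Phi(p,z)$ at $(0,p_0,0)$ is an isomorphism onto the range of $P_d$. By Lemma~\ref{pos} and the implicit function theorem,
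\[
\bu=e^{\vartheta\cdot\cT}\big(\Phi(p,z)+\bw\big),\qquad P_d\bw=0,\qquad |p-p_0|+|z|+\|\bw\|_\cH\lesssim\alpha,
\]
with $C^1$ parameters. Let $\mu=(\dot\vartheta-\lambda(p,z),(\dot p,\dot z)-\cX)$. By \eqref{nf},
\[
\dot\bw=(\cA-\dot\vartheta\cdot\cT)\bw+\cN(\Phi+\bw)-\cN(\Phi)+S+o(|S|)-\mu\cdot(\cT,\partial_p,\partial_z,\partial_{\bar z})\Phi .
\]
Here
\[
|\cN(\Phi+\bw)-\cN(\Phi)-\mathcal V\bw|\lesssim e^{-c|x|}(\alpha|w_1|+|w_1|^2)+|w_1|^3+|w_1|^5 .
\]
Applying $P_d$ gives $|\mu|\lesssim|S|+\alpha\|\bw\|_{\cH_-}$. In particular, $|\dot\vartheta-\lambda_0|\lesssim\alpha$.

For each $E$ put $a_k=(\cX_2^kS_E)(p(t),z(t))$, and let $b_k$ be the norm in $L^2(0,t_1)$ of the collection of all $a_k$. Since $a_k=O(|z|^{k+2})$, the lower bound in \eqref{nf} allows us to fix $K$ with $b_K=o(b_0)$. Put
\[
\fm=\alpha+\|\bw\|_{\mathcal S}+\|\mu\|_{L^2}+\sum_{k\le K}b_k ,
\]
and assume for the bootstrap that $\fm\le\alpha^{1/2}$. The last three terms in the bound for the nonlinearity are $O(\fm^2)$ in $L^1L^2$. Applying $P_c$, we obtain the equation of Lemma~\ref{lin} with $\|F\|_{L^1\cH+L^2\cH_+}=o(\fm)$. Hence
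\begin{equation}\label{wb}
\|\bw\|_{\mathcal S}+\|\mu\|_{L^2}\lesssim\alpha+b_0+o(\fm).
\end{equation}

\step{Step 2: the source is almost monochromatic.}
Evaluate $E$ at $\Omega_0$. The polynomial $\cX_2^kS_E$ has frequency $E$, so
\[
\|(\partial_t-iE)a_k-a_{k+1}\|_{L^2}\lesssim\alpha\fm .
\]
An integration by parts, whose boundary terms are $O(\alpha^4)$, gives
\[
b_k^2\le b_{k-1}b_{k+1}+o(\fm^2)\qquad(1\le k<K).
\]
By downward induction, $b_k=o(\fm)$ for $1\le k\le K$. So $\|(\partial_t-iE)a_0\|_{L^2}=o(\fm)$, and \eqref{wb} gives $\fm\lesssim\alpha+b_0$.

Extend $a_0$ by zero outside $[0,t_1]$. The jumps have size $O(\alpha^2)$. Therefore, outside any fixed neighborhood of $E$, the Fourier transform of $a_0$ has $L^2$ norm $o(\fm)$.

\step{Step 3: the radiated energy.}
The form $\fh$ is conserved by $\cL$, and its free part is invariant under $\cT$. Differentiating $\fh(\bw)$ in time therefore gives
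\[
\int_0^{t_1}\fh(\bw,P_cS)\,dt\lesssim\alpha^2+o(\fm^2).
\]
The source $S$ takes values in a finite-dimensional space, so Lemma~\ref{lin} lets us replace $\bw$ by $\bw^0$, at the cost of $O(\alpha\fm)+o(\fm^2)$. By Plancherel's theorem,
\[
\int_0^{t_1}\fh(\bw^0,P_cS)\,dt=\frac1{2\pi}\int_\R\mathfrak s_{E}\big(\hat S(E)\big)\,dE,\qquad
\mathfrak s_E(g)=\operatorname{Re}\fh\big((iE+0-\cL)^{-1}P_cg,P_cg\big).
\]
These Hermitian forms are bounded and continuous in $E$. They are nonnegative, because $\fh$ is positive on the range of $P_c$.

Let $g=(0,s)$ with $0\ne s\in\mathcal V_E$. Since $\cL$ is skew for $\fh$, the projections may be dropped from $\mathfrak s_E(g)$. Thus $\mathfrak s_E(g)=\operatorname{Re}\int iE\,\psi\cdot\bar s$, where $\psi$ is the outgoing solution of $\cP(E)\psi=s$. By Green's formula, this is a nonzero multiple of the squared amplitude of $\psi$. It is positive by Proposition~\ref{prof}(2).

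The frequencies $E$ are distinct, so Step 2 shows that the integral is at least $cb_0^2-o(\fm^2)$. We conclude that
\[
\fm^2\lesssim\alpha^2+b_0^2\lesssim\alpha^2+\alpha\fm+o(\fm^2).
\]
Hence $\fm\lesssim\alpha$. By continuity in $t_1$, the solution is global and this bound holds on $[0,\infty)$.

\step{Step 4: convergence.}
By \eqref{nf}, a power of $|z|$ is integrable in time. Since $\dot z$ is bounded, $z(t)\to0$.

The function $(\partial_t-\cA+\dot\vartheta\cdot\cT)\bw$ lies in $L^1\cH+L^2\cH_+$. Therefore $e^{-t\cA}e^{\vartheta(t)\cdot\cT}\bw(t)$ converges in $\cH$ to some $\bw_+$, with $\|\bw_+\|_\cH\lesssim\alpha$. By \eqref{dec} and density, $\bw(t)\to0$ in $\cH_-$. Hence $\mu(t)\to0$.

Charge and momentum are quadratic, and they are conserved by the free flow. Their values on $\bu$ thus equal the sums of their values on $\Phi_{p(t)}$ and on $\bw_+$, up to terms that tend to zero. Since they are local coordinates for $p$, it follows that $p(t)$ has a limit $p_+$, with $|p_+-p_0|\lesssim\alpha$. Finally, $\dot\vartheta\to\lambda(p_+)$. \qed

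\end{document}
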